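# Inventory routing has no constant-factor approximation: a tight log log lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known approximation ratio for the inventory routing problem with $N$ clients and $T$ days is $O(\log\log\min(N,T))$, due to Bosman and Olver. Whether a constant ratio is possible has been a long-standing open question. We show that every constant ratio is NP-hard to achieve. We also show that the Bosman–Olver ratio is optimal up to a constant factor unless NP has quasi-polynomial-time algorithms. Unconditionally, the standard LP relaxation has integrality gap $\Omega(\log\log(NT))$. All three results hold with one linear holding rate shared by all clients.

## 1. Introduction

An instance of the (uncapacitated) **inventory routing problem** (IRP) consists of a metric on a depot and $N$ clients, a horizon of $T$ days, and a demand for each client on each day. Each day, a vehicle may make a tour from the depot through any set of clients. A demand must be delivered on or before its due date, and early delivery incurs a holding cost. The goal is to minimize total tour length plus total holding cost. Holding costs are *uniform linear* if storing one unit for one day costs the same amount $\eta$ at every client. See [6] for a survey.

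The *standard LP relaxation* [2, 3] has a variable $y^S_\theta\ge0$ for visiting the set $S$ on day $\theta$, priced at the length of a shortest tour. Each demand of a client $v$ is fractionally assigned to days up to its due date, and pays the corresponding holding costs. At most $\sum_{S\ni v}y^S_\theta$ of it may be assigned to day $\theta$.

### Previous results

- Fukunaga, Nikzad and Ravi [4] obtained ratio $O(\log N)$, and a constant ratio when schedules are required to be nested and periodic.
- Nagarajan and Shi [3] obtained $O(\log T)$ in general, and $O(\log T/\log\log T)$ for polynomial holding costs.
- Bosman and Olver [2] obtained $O(\log\log\min(N,T))$ by rounding the standard LP.

In July 2026, Levi, Perakis and Zhang [5] list the last bound as the best known. They describe the existence of a constant-factor approximation on general metrics as a long-standing open question. The problem is APX-hard because it contains metric TSP [7]. To my knowledge, no superconstant hardness or integrality gap was known.

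### New results

**Theorem 1.** The following hold for IRP, even with uniform linear holding costs and one demand per client.

- **(a)** For every constant $\rho\geq 1$, approximation within factor $\rho$ is NP-hard.
- **(b)** For every $\varepsilon>0$ there is $c>0$ such that no polynomial-time algorithm achieves ratio $c\log\log(NT)$ for all sufficiently large $NT$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log^\varepsilon n)})$.
- **(c)** The standard LP has integrality gap $\Omega(\log\log(NT))$ on an infinite family of instances.

Since $NT\ge\min(N,T)$, parts (b) and (c) match the upper bound of [2].

### The idea

The starting point is the work of Bosman, van Ee, Jiao, Marchetti-Spaccamela, Ravi and Stougie [1] on replenishment with fixed turnover times. They distribute pieces of routes among *nested congruence classes of days*, so that a day's tour serves one chain of classes. Their lower-bound examples place clients along each route like the marks on a ruler: urgent clients are sparse and flexible clients are dense. One route can then serve all urgency levels at once. They use these examples to show that a restricted kind of schedule loses a logarithmic factor.

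We use nested classes and a ruler layout to prove a lower bound against all efficient algorithms. We arrange that serving all levels with the same routes requires solving a hard covering problem.

If the metric could change from day to day, encoding set cover would be easy [3]. With one fixed metric, a tour can cheat in two ways.

1. **It can switch routes at a shared client.** We make a switch alter a coordinate of the route irreversibly, as long as the tour keeps moving forward. More urgent clients can be served only when that coordinate matches the current day. So a tour cannot switch between two visits to more urgent clients.
2. **It can backtrack.** We repeat the construction at many length scales. Backtracking costs add up across scales, so at some scale a short tour hardly backtracks.

Several ingredients are borrowed. Section 3 is the Lund–Yannakakis reduction [11], with universal sets [12] and the colour symmetry of [8]. Section 4 obtains unique paths from strict convexity, as in Behrend [13] and Hesse [14]. The averaging over scales is a form of coarse differentiation, as used by Lee and Raghavendra [15]. A precedent for deriving $\log\log$ hardness from set cover is [16].

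Throughout, $[k]=\{1,\dots,k\}$ and logarithms are base 2.

## 2. The main reduction

We use two published results. Both are also stated in [10, Section 2].

**Fact A** ([8, Proposition 15]). There is $\varepsilon_0>0$ such that it is NP-hard to distinguish the following two kinds of 5-regular graphs:

- *yes-graphs*, which are 3-colourable;
- *no-graphs*, in which every 3-colouring leaves at least an $\varepsilon_0$ fraction of the edges monochromatic.

We may assume $\varepsilon_0\le1/5$, so that $K_6$ is a no-graph.

Consider the following game on a graph $G$. The verifier picks $u$ independent uniform pairs (edge, endpoint). It sends the tuple $x$ of edges to one prover and the tuple $y$ of endpoints to the other. The first prover answers with a *label* $a$ of $x$, which colours the two ends of each of the $u$ edges with distinct colours from $[3]$. There are $6^u$ labels. The second prover answers with an element of $[3]^u$. The verifier accepts if this element equals the restriction $a|_y$.

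For a no-graph and $u=1$, the acceptance probability is at most $1-\varepsilon_0/2$. The parallel repetition theorem then gives:

**Fact B** ([9]). There is $\gamma>0$ such that, for every no-graph and every $u\ge1$, the acceptance probability is at most $2^{-\gamma u}$.

Sections 3–7 prove the following.

**Theorem 2.** Given a 5-regular graph $G$ on $n$ vertices and an integer $C\ge1$, one can deterministically construct, in time $n^{2^{O(C)}}$, an integer $W\geq 1$ and an IRP instance with these properties.

- Holding costs are uniform linear, and each client has one demand.
- $\max(n,C)\le NT\le n^{2^{O(C)}}$.
- The standard LP has value at most $3W$.
- If $G$ is a yes-graph, then $\mathrm{OPT}\le3W$.
- If $G$ is a no-graph, then $\mathrm{OPT}\ge CW/2$.

**Proof of Theorem 1.** The gap between the two cases is $C/6$. For (a), take a constant $C>6\rho$.

For (b), let $n^{2^{\beta C}}$ bound both the running time and $NT$, and take $C=\lfloor(\varepsilon/\beta)\log\log n\rfloor$. The reduction takes time at most $n^{\log^\varepsilon n}$, and $\log\log(NT)\le(1+\varepsilon)\log\log n$. If $c<\varepsilon/(6\beta(1+\varepsilon))$, then $c\log\log(NT)<C/6$ for large $n$. An algorithm with that ratio would distinguish yes-graphs from no-graphs.

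For (c), take $G=K_6$ and let $C\to\infty$. The integrality gap is at least $C/6$, while $\log\log(NT)=O(C)$. ∎

## 3. A covering problem

A *rainbow colouring* of a $d$-uniform hypergraph colours its vertices with $\mathbb Z_d$ so that every edge contains every colour. A vertex set *misses* an edge if it is disjoint from it. Repeated edges are allowed and are counted with multiplicity.

**Lemma 3.** In time $n^{2^{O(C)}}$ one can construct a $d$-uniform hypergraph $H$ on a set $V$, with maximum degree at most $\Delta$, such that $d,\Delta\le2^{O(C)}$, $d$ divides $|V|$, and:

- if $G$ is a yes-graph, then $H$ has a rainbow colouring;
- if $G$ is a no-graph, then every $F\subseteq V$ misses at least $|V|/d-|F|/(2C)$ edges.

**Proof.** Let $k=8C$, and let $u$ be the least integer with $2^{-\gamma u}\le1/(4k^2)$. Put $d=6^u$, which is polynomial in $C$.

*Separating functions.* We need a family $\Phi$ of functions $[3]^u\to\{0,1\}$ with this property: for all disjoint $A_0,A_1\subseteq[3]^u$ with $|A_0|+|A_1|\le k$, some $f\in\Phi$ equals $1$ on $A_0$ and $0$ on $A_1$.

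There are at most $(2\cdot3^u+1)^k$ requirements, and a random function meets each with probability at least $2^{-k}$. Repeatedly choosing the function that meets the most remaining requirements gives $|\Phi|\le2^{O(C)}$, in time $2^{\mathrm{poly}(C)}$.

*Construction.* A *variable* is a pair $(j,x)\in\{0,1\}\times E(G)^u$. Let $\nu$ be the number of variables. Let $V$ consist of the triples $(j,x,a)$ in which $a$ is a label of $x$. Thus $|V|=d\nu$.

A *test* is a triple $(y,x_0,x_1)$, where $y\in V(G)^u$ and the edge tuples $x_0,x_1$ are both coordinatewise incident to $y$. It involves the variables $(0,x_0)$ and $(1,x_1)$. Each variable lies in $10^u$ tests, so there are $10^u\nu/2$ tests.

For each test and each $f\in\Phi$, create the edge
$$\{(j,x_j,a):\ j\in\{0,1\},\ f(a|_y)=j\}.$$
Every element of $[3]^u$ is the restriction of exactly $2^u$ labels of $x_j$, so this edge has size $d$. All degrees are at most $\Delta=10^u|\Phi|$.

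*Yes-graphs.* Fix a proper 3-colouring of $G$. Every label of $x$ arises from it by applying a unique tuple $g\in(S_3)^u$ of colour permutations, one per coordinate. Give $(j,x,a)$ the colour $g$, identifying the $d$ tuples with $\mathbb Z_d$ arbitrarily.

In any test, the two labels of colour $g$ have the same restriction to $y$. So exactly one of them lies in each edge of that test.

*No-graphs.* Suppose each variable is given one label. The two restrictions to $y$ then agree in at most a $2^{-\gamma u}$ fraction of the tests. Indeed, the first prover can use the labels of the variables $(0,x)$, while the second samples $x_1$ given $y$ and answers with the restriction of the label of $(1,x_1)$. Fact B applies to this strategy.

The claim is trivial if $|F|>2C\nu$, so assume $|F|\le2C\nu$. View $F$ as a list of labels for each variable. The two lists of a random test have expected total size at most $4C$. Hence at least half the tests are *light*, meaning that this total is at most $k$.

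For a test, let $A_j$ be the set of restrictions to $y$ of the labels listed for $(j,x_j)$. Choose a random label from each nonempty list, and an arbitrary label for the other variables. A light test with $A_0\cap A_1\ne\emptyset$ agrees with probability at least $1/k^2$. Such tests therefore form at most a $k^22^{-\gamma u}\le1/4$ fraction of all tests.

So at least a quarter of the tests are light with $A_0\cap A_1=\emptyset$. By the choice of $\Phi$, each of these has a missed edge. This gives at least $10^u\nu/8\ge\nu=|V|/d$ missed edges. ∎

## 4. Making switches irreversible

A *matching* is a family of pairwise disjoint sets. Given matchings $M_1,\dots,M_R$ on a set $\Lambda$, write $w\sim_p w'$ if $w=w'$ or some member of $M_p$ contains both. Each $\sim_p$ is an equivalence relation.

**Lemma 4.** In time $n^{2^{O(C)}}$ one can construct positive integers $R,b\le2^{O(C)}$, a set $\Lambda$ whose size is at least $n$ and divisible by $d$, and matchings $M_1,\dots,M_R$ of $d$-subsets of $\Lambda$, with these properties.

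- **(U)** If $w_0\sim_1w_1\sim_2\cdots\sim_Rw_R$ and $w_0=w_R$, then all the $w_p$ are equal.
- **(Y)** If $G$ is a yes-graph, some colouring $\mathrm{col}:\Lambda\to\mathbb Z_d$ is rainbow on every member of every $M_p$.
- **(N)** If $G$ is a no-graph, then for every $F\subseteq\Lambda$,
$$\bigl|\{(p,e):e\in M_p,\ e\cap F=\emptyset\}\bigr|\ \ge\ \frac{4R}{b}\left(\frac{C|\Lambda|}{d}-|F|\right).$$

**Proof.** Take $H$ from Lemma 3 and put $D=d\Delta$. Greedy colouring gives a map $\chi:V\to[D]$ that is injective on every edge. It also gives a partition of the edges into matchings $E_1,\dots,E_D$, some possibly empty. Set
$$\xi=\frac1{2D\Delta},\qquad R=\frac D{\xi^2},\qquad b=8CD,\qquad\Gamma=(\mathbb Z_{RD^2})^2.$$
For $a\in[D]$, let $\sigma_a=(a,a^2)\in\Gamma$.

*A sampling table.* We need a map $\kappa:[R]\times\Gamma\to[D]$ with the following property. For all $q\in[D]$ and all $Y_1,\dots,Y_D\subseteq\Gamma$, the set
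$$S=\{(p,z):z-p\sigma_a\in Y_a\text{ for all }a\in[D]\}$$
satisfies
$$|S\cap\kappa^{-1}(q)|\ \ge\ |S|/D-\xi R|\Gamma|.\tag{1}$$

For a uniformly random $\kappa$, Hoeffding's inequality bounds the failure probability of one such condition by $e^{-2\xi^2R|\Gamma|}=e^{-2D|\Gamma|}$. There are $D\,2^{D|\Gamma|}<e^{2D|\Gamma|}$ conditions, so a suitable $\kappa$ exists. Since $D,R,|\Gamma|\le2^{O(C)}$, exhaustive search finds one in time $2^{2^{O(C)}}$.

*Construction.* Let $\Lambda=V\times\Gamma$. For every $p\in[R]$, $z\in\Gamma$ and $e\in E_{\kappa(p,z)}$, put into $M_p$ the following *copy* of $e$:
$$\{(v,\ z-p\sigma_{\chi(v)}):v\in e\}.$$
For fixed $p$, an element $(v,y)$ determines $z$, and $v$ lies in at most one edge of $E_{\kappa(p,z)}$. So $M_p$ is a matching. Colouring $(v,y)$ with the rainbow colour of $v$ proves (Y).

*Proof of (U).* Write $w_p=(v_p,y_p)$ and $a_p=\chi(v_p)$. The relation $w_{p-1}\sim_pw_p$ gives
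$$y_p-y_{p-1}=p(\sigma_{a_{p-1}}-\sigma_{a_p}).$$
Summing over $p$ and using $y_R=y_0$ gives
$$\sum_{p=0}^{R-1}\sigma_{a_p}=R\sigma_{a_R}\quad\text{in }\Gamma.$$
As integers, the coordinates on both sides lie between $1$ and $RD^2$. So $\sum_{p<R}a_p=Ra_R$ and $\sum_{p<R}a_p^2=Ra_R^2$ hold over $\mathbb Z$. Hence $\sum_{p<R}(a_p-a_R)^2=0$, and all the $a_p$ are equal. Since $\chi$ is injective on edges, $w_{p-1}=w_p$ for every $p$.

*Proof of (N).* Define
$$F_{p,z}=\{v\in V:(v,z-p\sigma_{\chi(v)})\in F\}.$$
Then $\sum_{p,z}|F_{p,z}|=R|F|$.

Fix $e\in E_q$. Apply (1) with $Y_{\chi(v)}=\{y:(v,y)\notin F\}$ for $v\in e$, and with $Y_a=\Gamma$ for the remaining $a$. The number of copies of $e$ missed by $F$ is then at least
$$\frac1D\bigl|\{(p,z):e\cap F_{p,z}=\emptyset\}\bigr|-\xi R|\Gamma|.$$
Sum over the at most $\Delta|V|/d$ edges of $H$, and apply Lemma 3 to each $F_{p,z}$. The total number of missed copies is at least
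$$\frac RD\left(\frac{|\Lambda|}d-\frac{|F|}{2C}\right)-\frac{R|\Lambda|}{2Dd}=\frac R{2CD}\left(\frac{C|\Lambda|}d-|F|\right).$$
Since $R/(2CD)=4R/b$, this is (N). ∎

## 5. The network

Set
$$B=b^2,\qquad h=BR+1,\qquad K=h^2,\qquad m=KB,\qquad L=h^K,\qquad W=\frac{L|\Lambda|^m}{d}.$$
For $0\le s\le K$, let $\ell_s=h^{K-s}$. Let $\pi$ be the Erdős–Szekeres permutation of $[B]$:
$$b,b-1,\dots,1,\quad 2b,2b-1,\dots,b+1,\quad\dots,\quad b^2,\dots,b^2-b+1.$$
It has no monotone subsequence longer than $b$.

**Positions.** Each $x\in\{1,\dots,L-1\}$ has a unique *scale* $s\in[K]$ such that $\ell_s$ divides $x$ and $\ell_{s-1}$ does not. It can be written uniquely as
$$x=q\ell_{s-1}+\bigl((j-1)R+p\bigr)\ell_s,\qquad0\le q<h^{s-1},\quad j\in[B],\quad p\in[R].\tag{2}$$
Define $p(x)=p$, and define the *level* of $x$ to be
$$i(x)=(s-1)B+\pi(j).$$
Thus scale $s$ uses levels $(s-1)B+1,\dots,sB$, and finer scales use larger levels.

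**The graph.** A *route* is a vector $\lambda\in\Lambda^m$. For each $x\in\{0,\dots,L\}$, the nodes at position $x$ are the classes of the following equivalence relation on routes.

- At $x=0$, all routes are equivalent. This single node is the depot.
- At $0<x<L$, two routes are equivalent if they agree outside coordinate $i(x)$ and their entries in coordinate $i(x)$ are related by $\sim_{p(x)}$.
- At $x=L$, each route is its own class.

For each route $\lambda$ and each $x\in[L]$, add an undirected unit-length edge between the classes of $\lambda$ at positions $x-1$ and $x$. We keep parallel edges, so every edge belongs to exactly one route. Each route thus forms a path of length $L$ from the depot.

**Clients.** A node at position $0<x<L$ is a *client* if the entries of its routes in coordinate $i=i(x)$ form a member $e$ of $M_{p(x)}$. We write this client as $(x,\lambda_{-i},e)$, where $\lambda_{-i}$ lists the other coordinates. It has the scale and level of $x$, and it lies on exactly $d$ routes.

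**Days.** For now, days are also indexed by $\Lambda^m$. The client $(x,\lambda_{-i},e)$ is *available* on day $t$ if
$$t_k=\lambda_k\quad\text{for all }k>i.$$
In particular, every client on route $t$ is available on day $t$.

If $t$ is read in base $|\Lambda|$ with $t_m$ least significant, the available days form a congruence class modulo $|\Lambda|^{m-i}$. These are nested classes of the kind used in [1]. Section 7 turns them into intervals of time.

A *dated tour* is a closed walk from the depot together with a day $t$. It *serves* the clients that it visits and that are available on day $t$. A *cover* is a finite collection of dated tours that serves every client. Several tours may have the same day.

**Proposition 5.** If $G$ is a yes-graph, there is a cover of total length at most $2W$. Each of its tours goes out and back along a route $t$ on day $t$.

**Proof.** Take the colouring from (Y). Choose $r\in\mathbb Z_d$ so that at most $|\Lambda|^m/d$ routes satisfy $\sum_k\mathrm{col}(t_k)=r$, and use these routes. Their total out-and-back length is at most $2W$.

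For any client $(x,\lambda_{-i},e)$, the set $e$ contains an element of colour $r-\sum_{k\ne i}\mathrm{col}(\lambda_k)$. So one of the chosen routes passes through the client and serves it. ∎

## 6. Every cover of a no-instance is long

**Proposition 6.** If $G$ is a no-graph, every cover has total length $Z\ge CW/2$.

Fix a cover. Along each tour, the position starts and ends at $0$ and changes by $\pm1$ on every edge.

### 6.1 Steps at each scale

Fix $0\le s\le K$. The *$s$-times* of a tour are its start and the times at which it reaches a multiple of $\ell_s$ different from the last multiple of $\ell_s$ it visited. An *$s$-step* is the part of the tour between consecutive $s$-times.

An $s$-step starting at position $x$ ends at $x\pm\ell_s$, and stays strictly between $x-\ell_s$ and $x+\ell_s$ until then. We assign to the step all its node visits except the last. From the final $s$-time onward, the only multiple of $\ell_s$ visited is $0$. So every visit to a scale-$s$ client is assigned to some $s$-step.

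Let $A_s$ be the total number of $s$-steps in the cover, and put $Z_s=\ell_sA_s$. Then $0\le Z_s\le Z$.

Now let $s\ge1$. Every $(s-1)$-time is an $s$-time, and every $(s-1)$-step consists of at least $h$ $s$-steps. Call an $(s-1)$-step *straight* if it consists of exactly $h$ of them. These then all go in the same direction. Call an $s$-step *stray* if it is not part of a straight $(s-1)$-step.

A non-straight $(s-1)$-step consists of $h+g$ $s$-steps for some $g\ge1$. It contributes $g$ to $A_s-hA_{s-1}$, and $h+g\le2hg$. Each $s$-step after the final $(s-1)$-time of its tour contributes $1$. Therefore
$$\#\{\text{stray }s\text{-steps}\}\ \le\ 2h(A_s-hA_{s-1}).\tag{3}$$

### 6.2 What one step can serve

An $s$-step can serve a scale-$s$ client only at its starting position.

**Claim 7.** Suppose an $s$-step of a tour dated $t$ starts at a position $x$ of scale $s$. Put $i=i(x)$. Consider the edges of the step together with the edge immediately before it.

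1. The routes of these edges agree in all coordinates of $[sB]\setminus\{i\}$. Their entries in coordinate $i$ are related by $\sim_{p(x)}$.
2. Let $\mu$ be any one of these routes. If the step serves a client $(x,\lambda_{-i},e)$, then
$$\mu_i\in e,\qquad\lambda_k=\mu_k\ \text{ for }k\in[sB]\setminus\{i\},\qquad\lambda_k=t_k\ \text{ for }k>sB.$$

In particular, every $s$-step serves at most one scale-$s$ client.

**Proof.** Two consecutive edges in this list meet either at position $x$ or at a position of scale greater than $s$. In the first case only coordinate $i$ can change, and it stays in its $\sim_{p(x)}$ class. In the second case only a coordinate larger than $sB$ can change. This proves part 1.

A client visited by the step is incident to one of these edges, which gives the first two assertions of part 2. The third follows from availability, since $i\le sB$. The three assertions determine the client, because $M_{p(x)}$ is a matching. ∎

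### 6.3 What a straight step can serve

Partition the scale-$s$ clients into *cells*. Two clients are in the same cell if they have the same $q$ in (2), the same level $i$, and the same $\lambda_{-i}$. There are
$$h^{s-1}B|\Lambda|^{m-1}$$
cells. The clients of each cell correspond bijectively to the pairs $(p,e)$ with $p\in[R]$ and $e\in M_p$.

Fix a straight $(s-1)$-step of a tour dated $t$. Its first $s$-step starts at a multiple of $\ell_{s-1}$, so it serves no scale-$s$ client. Its other $BR$ $s$-steps form $B$ consecutive *blocks* of $R$ steps each.

Within a block, all starting positions have the same level, and $p(x)$ runs through $1,\dots,R$ or the reverse. The $B$ blocks have distinct levels, ordered according to $\pi$ or its reverse.

Call a block *used* if it serves a scale-$s$ client. Call a used block *pinned* if, within this straight step, there is a used block of smaller level before it and also one after it.

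**Claim 8.**

1. At most $2b$ used blocks of the straight step are not pinned.
2. All scale-$s$ clients served by one block lie in one cell.
3. If a pinned block of level $i$ serves a scale-$s$ client $(x,\lambda_{-i},e)$, then $t_i\in e$.

**Proof.** The used blocks with no smaller used level before them have decreasing levels. Those with no smaller used level after them have increasing levels. By the choice of $\pi$, there are at most $b$ of each kind. This proves part 1.

After each of the $h$ $s$-steps, record the first $sB$ coordinates of the route of its last edge. Call this vector the *state*. By Claim 7(1), a block of level $i$ changes only coordinate $i$ of the state. By Claim 7(2), all scale-$s$ clients it serves then have the same $\lambda_{-i}$. They also have the same $q$ and $i$, which proves part 2.

Now consider a pinned block of level $i$. Whenever a block of level $i'<i$ serves a scale-$s$ client, availability forces coordinate $i$ of that client to equal $t_i$. By Claim 7(2), coordinate $i$ of the state equals $t_i$ at that point. This happens both before and after the pinned block, and no other block changes coordinate $i$. So coordinate $i$ equals $t_i$ both on entering and on leaving the pinned block.

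By Claim 7(1), the $R+1$ successive values of this coordinate across the block, read in order of increasing position, form a chain
$$t_i=w_0\sim_1w_1\sim_2\cdots\sim_Rw_R=t_i.$$
By (U), all these values equal $t_i$. Claim 7(2) now gives part 3. ∎

### 6.4 Counting

Fix $s\in[K]$. For each scale-$s$ cell $X$, of level $i$ say, define a set $F_X\subseteq\Lambda$ as follows. For every pinned block that serves a client of $X$, put $t_i$ into $F_X$, where $t$ is the day of that block's tour. By Claim 8(2), each block contributes to at most one cell. Hence
$$\sum_X|F_X|\le BA_{s-1}.$$

By Claim 8(3), a client $(p,e)$ of $X$ with $e\cap F_X=\emptyset$ is not served by any pinned block. Apply (N) to every cell and sum. The number of scale-$s$ clients not served by pinned blocks is at least
$$\frac{4R}b\left(\frac{Ch^{s-1}B|\Lambda|^m}{d}-BA_{s-1}\right)=\frac{4Rb}{\ell_{s-1}}\,(CW-Z_{s-1}).\tag{4}$$
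Here we used $B=b^2$ and $h^{s-1}\ell_{s-1}=L$.

Each of these clients must be served by a used block that is not pinned, or by a stray $s$-step. By Claim 7, Claim 8(1) and (3), their number is at most
$$2bRA_{s-1}+2h(A_s-hA_{s-1})=\frac{2bRZ_{s-1}+2h^2(Z_s-Z_{s-1})}{\ell_{s-1}}.\tag{5}$$

Comparing (4) and (5) gives
$$CW\ \le\ \frac32Z_{s-1}+\frac{h^2}{2Rb}(Z_s-Z_{s-1}).$$
Average this over $s=1,\dots,K$. The last term telescopes, and $K=h^2$, so
$$CW\ \le\ \frac32Z+\frac{Z_K-Z_0}{2Rb}\ \le\ 2Z.$$
This proves Proposition 6. ∎

## 7. From availability to linear holding costs

We now prove Theorem 2. Use the shortest-path metric of the network, restricted to the depot and the $N$ clients. Every tour in this metric expands to a closed walk of the same length in the network.

Identify $\Lambda$ with $\{0,\dots,|\Lambda|-1\}$, and set
$$Q=2CWN|\Lambda|,\qquad T=Q^m,\qquad\eta=\frac1{N|\Lambda|Q^{m-1}}.$$
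The calendar days are $0,\dots,T-1$, and $\eta$ is the holding rate. For $0\le j\le m$, define
$$\alpha_j(\lambda)=\sum_{k>j}\lambda_kQ^{k-1}.$$
This is a multiple of $Q^j$, and it determines $\lambda_{j+1},\dots,\lambda_m$. For $i<j$, induction on $j$ using $\lambda_k+1\le|\Lambda|\le Q$ gives
$$\alpha_j(\lambda)\le\alpha_i(\lambda)\qquad\text{and}\qquad\alpha_i(\lambda)+Q^i\le\alpha_j(\lambda)+|\Lambda|Q^{j-1}.\tag{6}$$

The client $(x,\lambda_{-i},e)$ has a single demand of $Q^{m-i}$ units, due on calendar day
$$\alpha_i(\lambda)+|\Lambda|Q^{i-1}.$$

**Size.** We have $m\le2^{O(C)}$, $L\le2^{2^{O(C)}}$ and $|\Lambda|\le n^{2^{O(C)}}$. Also $N,W\le L|\Lambda|^m$. So $N$, $W$, $Q$, $T$ and the construction time are all at most $n^{2^{O(C)}}$, even if the full demand table is written out. Moreover, $T\ge Q\ge\max(n,C)$.

**Yes-graphs.** Run each route $t$ of Proposition 5 on calendar day $\alpha_0(t)$. Distinct routes get distinct days. For a level-$i$ client on route $t$, (6) shows that this day lies between $\alpha_i(t)$ and the client's due date. Its holding cost is therefore at most
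$$\eta\,Q^{m-i}\,|\Lambda|Q^{i-1}=1/N.$$
The total cost is at most $2W+1\le3W$.

**The LP.** For any $G$, give weight $1/d$ to the client set of every route $t$ on calendar day $\alpha_0(t)$. Every client lies on exactly $d$ routes, so its demand can be split equally among them. By the same calculation, the cost is at most $2W+1\le3W$.

**No-graphs.** Suppose a solution costs less than $CW/2$. We may assume that each demand is delivered entirely at the last visit on or before its due date.

Delivering to a level-$i$ client on a day $\theta\le\alpha_i(\lambda)-Q^i/2$ would incur holding cost at least $\eta Q^m/2=CW$. So its delivery day satisfies
$$\alpha_i(\lambda)-Q^i/2<\theta\le\alpha_i(\lambda)+|\Lambda|Q^{i-1}.$$
By (6) and $|\Lambda|\le Q/2$, it follows that
$$-Q^j/2<\theta-\alpha_j(\lambda)\le Q^j/2\qquad\text{for every }j\ge i.\tag{7}$$
For given $\theta$ and $j$, only one multiple of $Q^j$ can take the place of $\alpha_j(\lambda)$ in (7).

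For each calendar day $\theta$ with a delivery, choose a client of smallest level that receives a delivery that day. Let $t$ be any route through it. If $(x,\lambda_{-i},e)$ is any client receiving a delivery that day, applying (7) to both clients with $j=i$ gives $\alpha_i(\lambda)=\alpha_i(t)$. So this client is available on day $t$ in the sense of Section 5.

Dating each tour by its $t$ therefore produces a cover of length less than $CW/2$. This contradicts Proposition 6 and completes the proof of Theorem 2. ∎

## 8. Remarks

**Trees and time windows.** Charging each day for a tree instead of a tour, as in [2], changes costs by at most a factor of 2. So Theorem 1 also holds in that model.

If $\Lambda^m$ is ordered lexicographically from the last coordinate, the availability sets of Section 5 form a laminar family of intervals. Propositions 5 and 6 therefore give the same lower bounds for the *Steiner tree over time* problem of [2], even with laminar time windows.

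**Randomized algorithms.** The reduction is deterministic. Parts (a) and (b) of Theorem 1 thus extend to randomized algorithms under the corresponding assumptions on bounded-error randomized time.

**What remains open.** The argument does not settle the submodular joint replenishment problem or the fixed-turnover problem of [1]. It also leaves open whether the $\log\log$ bound follows from $\mathrm P\ne\mathrm{NP}$ alone.
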